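\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator\id{id}
\DeclareMathOperator\Lin{Lin}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ev{ev}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\SP{Sp}
\DeclareMathOperator\SU{SU}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\de{{\rm d}}
\newcommand\e{\varepsilon}
\newcommand\ox{\otimes}
\newcommand\la{\lambda}

\newcommand\dC{{\mathbf C}}
\newcommand\dR{{\mathbf R}}
\newcommand\dZ{{\mathbf Z}}
\newcommand\dF{{\mathbf F}}
\newcommand\dA{{\mathbf A}}
\newcommand\rK{{\rm K}}

\newcommand\cB{{\cal B}}
\newcommand\cE{{\cal E}}
\newcommand\cH{{\cal H}}
\newcommand\cK{{\cal K}}
\newcommand\cO{{\cal O}}
\newcommand\cU{{\cal U}}
\newcommand\cX{{\cal X}}

\newcommand\fg{{\mathfrak g}}
\newcommand\fh{{\mathfrak h}}
\newcommand\fk{{\mathfrak k}}
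\newcommand\fm{{\mathfrak m}}

\begin{document}

\title{Construction of Dirac Operators on Quantum Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

{\small {\bf Abstract.} The invariant differential operators on a symmetric
space $G/K$ of a compact simple Lie group are carried over to its coideal
quantizations, in every rank and type and for every $q>0$. Each operator
keeps its spectrum, and its commutators with the quantized functions have
lower order. Consequently each of these quantum symmetric spaces has an
equivariant regular spectral triple of the classical dimension. It also has
a covariant de Rham complex of classical size and cohomology, in which the
Leibniz rule holds up to bounded operators. Every $\rK$-theory class of
$G/K$ is shown to deform, and its pairing with the quantum Dirac operator is
the classical index.

}

\section{Introduction}

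One would like a quantum homogeneous space to have a differential geometry
of the same dimension as the manifold it deforms. Covariant differential
calculi in the sense of Woronowicz (cf.~\cite{Wo}) achieve this for the
standard quantizations of irreducible flag manifolds (cf.~\cite{HK}). But
the calculi constructed by Hermisson \cite{He} on the quantized
$\SU(N)/\SO(N)$ and $\SU(N)/\SP(N)$ have one dimension too many, and even
the non-standard quantum 2-spheres have no two-dimensional exterior algebra
(cf.~\cite{Po}). A spectral triple in the sense of Connes (cf.~\cite{Co})
asks instead for a Dirac operator $D$ such that the differentials
$\de a=[D,a]$ are bounded. Equivariant Dirac operators with the classical
spectrum were found for $\SU_q(2)$ in \cite{DLSSV}, and by Neshveyev and
Tuset \cite{NT1} for all $q$-deformed compact groups and, in twisted form,
for their quotients by quantum subgroups; see \cite{Kr} for another
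construction on flag manifolds. The quantum symmetric spaces of Noumi,
Dijkhuizen, Sugitani and Letzter (cf.~\cite{Di,Le,NS}) are not quotients by
quantum subgroups. Among them, the published cases known to us are the
2-spheres and the 4-sphere, which were treated by explicit calculation
(cf.~\cite{DLPS,DDL,DDLW}).

In this paper the problem is solved for all quantum symmetric spaces of
compact simple groups. Section \ref{genfacts} recalls the formal comparison
of these spaces with the cyclotomic Knizhnik--Zamolodchikov equation, due to
De Commer, Neshveyev, Tuset and Yamashita \cite{DNTY2}, and proves that the
series we need converge. Section \ref{mainres} contains the main result,
Theorem \ref{constr}. Its proof rests on an interpolation of the
differential operator between the three finite poles of the equation; the
idea of following a Dirac operator along a Knizhnik--Zamolodchikov equation
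is taken from \cite{NT1}. In Section \ref{index} we prove the index theorem,
Theorem \ref{thindex}, and discuss examples.

\section{Definitions and general facts}
\label{genfacts}

Let $G$ be a simply connected compact simple Lie group with complexified Lie
algebra $\fg$, Cartan subalgebra $\fh$, simple roots $\alpha_i$ and
fundamental weights $\omega_i$. Modules over $G$ and its subgroups are
finite-dimensional and unitary. The irreducible $G$-module $V_\la$ has
highest weight $\la$ and unit highest weight vector $x_\la$. We put $q=e^h$
and follow the conventions of \cite{DNTY2} for $U_q(\fg)$, its generators
$E_i,\,F_i,\,K_i$, its compact involution and its $R$-matrix $R$.
\emph{Analytic} means real-analytic in $h$ on all of $\dR$,
\emph{meromorphic} means a quotient of analytic functions, and
\emph{generic} means outside a countable set. Meromorphic functions are
identified with their Laurent series at $h=0$. Recall that the kernels of an
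analytic matrix function contain an analytic subbundle which agrees with
them for generic $h$.

The Gram matrices of the vectors $F_{i_1}\cdots F_{i_k}x_\la$ are analytic
and of constant rank. Hence the irreducible $*$-representations of
$U_q(\fg)$ can be realized on the Hilbert spaces $V_\la$, with fixed weight
spaces, analytically in $h$ and classically at $h=0$. Every $G$-module thus
becomes a $U_q(\fg)$-module, with the same intertwiners. The two tensor
products define comultiplications $\Delta_0$ and $\Delta_h$ on
$\cU=\prod_\la\End(V_\la)$. Let $t\in\fg\ox\fg$ be the canonical invariant
tensor and $\Phi$ Drinfeld's Knizhnik--Zamolodchikov associator, which is
unitary and analytic. A \emph{Drinfeld twist} is a counital invertible
element $F\in\prod_{\la,\mu}\End(V_\la\ox V_\mu)$ with
\begin{equation}
\label{twist}
\begin{gathered}
\Delta_h=F\,\Delta_0(\cdot)\,F^{-1},\qquad R=F_{21}\,e^{-ht}\,F^{-1},\\
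(F\ox1)\,(\Delta_0\ox\id)(F)=(1\ox F)\,(\id\ox\Delta_0)(F)\,\Phi .
\end{gathered}
\end{equation}

The Hopf $*$-algebra $\cH=\cO(G_q)=\bigoplus_\la V_\la^*\ox V_\la$ is
spanned by the matrix coefficients $c_{f,v}$, $f\in V^*$, $v\in V$. Its Haar
functional $\varphi$ gives the scalar product $\varphi(a^*b)$. The summands
are orthogonal, and on $V_\la^*\ox V_\la$ the scalar product is the tensor
product of one on $V_\la^*$ with the given one on $V_\la$. If $(f^k)$ is
dual to an orthonormal basis of a module $V$, then
\begin{equation}
\label{norm}
\sum\nolimits_k c_{f^k,v}^{\,*}\;c_{f^k,v}=\|v\|^2\,1 .
\end{equation}

We fix an involution $\theta\neq\id$ of $\fg$ in Satake form. Let
$\cB=\cB_h$ be one of Letzter's right coideal $*$-subalgebras of $U_q(\fg)$
attached to $\theta$, parametrized as in \cite[Sect.~4]{DNTY2}. If the
symmetric space is Hermitian, there is one real parameter; it is arbitrary,
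and we keep it independent of $h$. Otherwise there is none. The following
properties can be read off from the generators.
\begin{enumerate}
\item[(a)] The finitely many generators act analytically on each $V_\la$. At
$h=0$ they generate $U(\fk)$, where $\fk$ is the complexified Lie algebra of
a subgroup $K$ conjugate to $G^\theta$.
\item[(b)] $\cB$ contains $\fh^\theta$ and, for each $i$, an element $B_i$
which is $F_i$ plus terms whose weights are zero or sums of positive roots.
\item[(c)] If $\theta\alpha_i=-\alpha_i$ and $h\neq0$, then $B_i$ is a
multiple of $\zeta F_i+\bar\zeta F_i^*+r\,(K_i^{-1}-1)$ with $|\zeta|=1$,
$r\in\dR$.
\end{enumerate}
Let $V^\cB$ be the space of vectors on which $\cB$ acts by the counit $\e$.
The function algebra of the \emph{quantum symmetric space} is the left
coideal $*$-subalgebra
\begin{displaymath}
\cX=\cX_h=\Lin\{c_{f,v}\;|\;f\in V_\la^*,\ v\in V_\la^\cB\}\subset\cH .
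\end{displaymath}
Its closure in the $C^*$-algebra $C(G_q)$ is denoted by $\overline\cX_h$, so
that $\overline\cX_0=C(G/K)$.

Let $\sigma$ be the involution with fixed group $K$, let $\fg=\fk\oplus\fm$
and $t=t^\fk+t^\fm$ be the corresponding decompositions, and let $C^\fk$ be
the Casimir element of $t^\fk$. In the Hermitian case $Z$ denotes a central
element of the Lie algebra of $K$ which has eigenvalues $\pm i$ on
$\fm=\fm_+\oplus\fm_-$. Otherwise $Z=0$. For a $K$-module $W_0$ and
$G$-modules $V'$, $V$, the cyclotomic Knizhnik--Zamolodchikov equation on
$W_0\ox V'\ox V$, with legs numbered $0,\,1,\,2$, is
\begin{gather*}
Y'(w)=A(w)\,Y(w),\qquad
A(w)=\frac{A_{-1}}{w+1}+\frac{A_0}{w}+\frac{A_1}{w-1},\\
A_{-1}=\hbar\,(t^\fk_{12}-t^\fm_{12}),\qquad
A_0=\hbar\,(2\,t^\fk_{01}+C^\fk_1)+s\,Z_1,\qquad A_1=\hbar\,t_{12},
\end{gather*}
where $\hbar=h/\pi i$. For real $h$ and $s$ the residues are skew-adjoint.
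Therefore the normalized monodromy
\begin{equation}
\label{psi}
\Psi=\lim_{\delta\downarrow0}\;
\delta^{-A_1}\,Y_\delta(1-\delta)\,\delta^{A_0},
\qquad Y_\delta'=A\,Y_\delta,\quad Y_\delta(\delta)=1,
\end{equation}
is unitary and real-analytic in $(h,s)$. It commutes with $K$ and makes the
$K$-modules a right module category over the $G$-modules with associator
$\Phi$ (cf.~\cite{DNTY1,En,EE}). In all formulae below $W_0$ is trivial, so
that $\Psi$ acts on $V'\ox V$.

We quote the following result from \cite[Thms.~5.4, 5.8, 5.10]{DNTY2}. In it
$h$ is a formal variable.

\begin{theorem}
\label{formal}
There exist $s\in\dR[[h]]$, equal to $0$ in the non-Hermitian case, a formal
Drinfeld twist $F$ and an element $j\in\cU[[h]]$, both congruent to $1$
modulo $h$, with the following properties. For every $G$-module $V$, the map
$j$ carries $V^K[[h]]$ onto $V[[h]]^\cB$ and conjugates $\End_K(V)[[h]]$
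onto $\End_\cB(V[[h]])$. For $v'\in V'^K$ and $v\in V^K$,
\begin{equation}
\label{mult}
jv'\ox jv=F\,\Delta_0(j)\,\Psi\,(v'\ox v).
\end{equation}
In the Hermitian case $J=j\,\exp(-h\,C^\fk+\pi(1-is)Z)\,j^{-1}$ satisfies
\begin{equation}
\label{refl}
R_{21}\,(1\ox J)\,R\,(jv'\ox w)=jv'\ox Jw\qquad(v'\in V'^K,\ w\in V).
\end{equation}
\end{theorem}

This is the equivalence of module categories established there, evaluated at
the trivial $K$-module. Equation \eqref{refl} is the octagon identity for
the ribbon braid $\exp(-\pi iA_0)$, untwisted by means of
$\sigma=\Ad\exp(\pi Z)$, together with its naturality with respect to
$v':\dC\to V'$. A different realization of the $U_q(\fg)$-modules on
$V_\la[[h]]$ can be absorbed into $F$ and $j$, so we may use the Taylor
series of ours.

Let $\Lambda=\{\la\;|\;V_\la^K\neq0\}$. By the Cartan--Helgason theorem,
$\dim V_\la^K\le1$, and $\la\in\Lambda$ exactly if $\la$ vanishes on
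$\fh^\theta$ and $(\la,\alpha_i^\vee)$ is even whenever
$\theta\alpha_i=-\alpha_i$. The next statement is due to Letzter for
indeterminate $q$. We need it for every real $h$.

\begin{lemma}
\label{spher}
We have $\dim V_\la^\cB=\dim V_\la^K$ for all $h\in\dR$. For $h\neq0$ a
nonzero vector of $V_\la^\cB$ is orthogonal neither to the highest nor to
the lowest weight vector.
\end{lemma}

\begin{proof}
Let $h\neq0$ and $0\neq v\in V_\la^\cB$. By (b) and induction on the
weights, $V_\la=\cB\,x_\la$. Using the $B_i^*$ one sees in the same way that
the lowest weight vector generates $V_\la$. The functional
$\langle v,\cdot\rangle$ is $\cB$-invariant, whence the second assertion and
$\dim V_\la^\cB\le1$. It also follows that $\la$ vanishes on $\fh^\theta$.
An element as in (c) is invertible on the irreducible
$U_q(\mathfrak{sl}_2)$-modules of even dimension
(cf.~\cite[Thm.~4.3]{Ko}), which gives the parity condition. Thus
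$\dim V_\la^\cB\le\dim V_\la^K$. By Theorem \ref{formal} equality holds for
generic $h$, and the dimension of a kernel can only jump upwards.
\end{proof}

For $\la\in\Lambda$ we can therefore choose an analytic unit vector
$v_\la\in V_\la^\cB$. Its value at $h=0$ is denoted by $e_\la\in V_\la^K$.

\begin{lemma}
\label{conv}
The twist $F$ in Theorem \ref{formal} can be chosen analytic, and unitary
for every $h\in\dR$.
\end{lemma}

\begin{proof}
For an invertible central element $z=(z_\la)$ we may replace $F$ by
$(z\ox z)\,F\,\Delta_0(z)^{-1}$ and $j$ by $zj$. This multiplies $F$ by
$z_\la z_\mu/z_\nu$ on the $V_\nu$-isotypic part of $V_\la\ox V_\mu$. Let
$u_i(h)$ be an analytic unit highest weight vector of weight
$2\omega_i-\alpha_i$ in $V_{\omega_i}\ox V_{\omega_i}$. Following
\cite{NT2}, we impose the normalization
\begin{equation}
\label{normal}
F\,(x_\la\ox x_\mu)=x_\la\ox x_\mu,\qquad F\,u_i(0)=u_i(h).
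\end{equation}
It can be achieved for the formal twist. Indeed, by \eqref{twist} the
eigenvalues of $F$ on the vectors $x_\la\ox x_\mu$ form a symmetric
2-cocycle on the free commutative monoid of dominant weights, hence a
coboundary. After removing it we can still take for $z$ any character of the
weight lattice with values in the divisible group $1+h\,\dC[[h]]$, and
prescribe its values on the $\alpha_i$.

For a real number $h\neq0$, any two Drinfeld twists are related by some $z$
(cf.~\cite{NT2}). If both satisfy \eqref{normal}, then $z$ is a character
trivial on the roots, and they coincide. Now \eqref{twist} and
\eqref{normal} are countably many polynomial equations in the entries of $F$
and $F^{-1}$, with analytic coefficients. Let $\dF$ be the countable field
generated by these coefficients, and $\dF'\subset\dC((h))$ the field
generated over $\dF$ by the entries of the formal solution. For generic $h$,
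evaluation embeds $\dF$ into $\dC$. If $\dF'\neq\dF$, this embedding has at
least two extensions to $\dF'$, and these give two different complex
solutions. Hence $\dF'=\dF$, that is, $F$ is meromorphic.

Since $R^*=R_{21}$ and $\Phi$ is unitary, $(F^*)^{-1}$ is a solution along
with $F$. So $F$ is unitary for generic $h$. Its entries are then bounded
and have no poles.
\end{proof}

In the Hermitian case only the constant term of $s$ is computed in general
in \cite{DNTY2}. We follow the suggestion made there to recover $s$ from the
eigenvalues of $J$.

\begin{lemma}
\label{param}
The series $s$ is a real-valued analytic function.
\end{lemma}

\begin{proof}
Suppose we are in the Hermitian case. The $K$-module $\fg$ is the
multiplicity-free sum of $\fm_+$, $\fm_-$, the centre of $\fk$ and the
simple ideals of $\fk$. By Theorem \ref{formal} the algebras $\End_\cB(\fg)$
contain an analytic bundle of commutative $*$-algebras with fibre
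$\End_K(\fg)$ at $h=0$. Its minimal projections are analytic, and their
Taylor series are the conjugates by $j$ of the classical ones. Let $p_\pm$
correspond to $\fm_\pm$. On $\fg$ we have
\begin{displaymath}
J=y\,a\,p_++y^{-1}a\,p_-+J_0,\qquad y=e^{\pi s},
\end{displaymath}
where $J_0$ is analytic and $a$ is an analytic function without zeros. For
$T\in\End(\fg)$ let $L(T)$ be the collection of the maps
\begin{displaymath}
\fg\ni w\mapsto R_{21}\,(1\ox T)\,R\,(v_\la\ox w)-v_\la\ox Tw,
\qquad\la\in\Lambda .
\end{displaymath}
Equation \eqref{refl} says that $y\,a\,L(p_+)+y^{-1}a\,L(p_-)=-L(J_0)$.

We claim that $L(p_+)$ and $L(p_-)$ are linearly independent for every real
$h\neq0$. Let $T\in\Lin\{p_+,\,p_-\}$ and $L(T)=0$. The kernel $M$ of $T$ is
a nonzero $\cB$-submodule, and $R\,(v_\la\ox M)\subset V_\la\ox M$. The
$R$-matrix is triangular. We pair the first leg with the appropriate one of
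the highest and the lowest weight vector, of weight $\mu$ say. By Lemma
\ref{spher} it follows that $M$ is stable under the operator which is
$q^{-(\mu,\nu)}$ on the weight space of weight $\nu$. As $\la$ runs through
$\Lambda$, these $\mu$ span the annihilator of $\fh^\theta$. Since $M$ is
also stable under $\fh^\theta$, it is a sum of weight spaces. By (b) it is
then stable under all $F_i$ and $F_i^*$. Thus $M=\fg$ and $T=0$, as claimed.

By Cramer's rule $y$ and $y^{-1}$ are meromorphic and have no pole at any
$h\neq0$. Being power series, they have none at $0$. So $y$ is analytic
without zeros. Its Taylor coefficients are real and $y(0)>0$, hence $y>0$.
\end{proof}

From now on $h$ is real, $F$ is the twist of Lemma \ref{conv}, and $\Psi$ is
formed with $s=s(h)$.

\section{Construction}
\label{mainres}

For a $K$-module $W$ we set
\begin{displaymath}
\cE_W=\bigoplus\nolimits_\la V_\la^*\ox(V_\la\ox W)^K\;\subset\;\cH\ox W ,
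\end{displaymath}
with the left coaction and the scalar product inherited from $\cH\ox W$. The
underlying vector space does not depend on $h$. It is the space of
$G$-finite sections of the bundle $G\times_KW$. For any $G$-module $V$,
$f\in V^*$ and $\xi\in(V\ox W)^K$ we have the element $c_{f,\xi}\in\cE_W$.
We let $\cE_\dC$ act on $\cE_W$ by
\begin{equation}
\label{action}
c_{f',v}\cdot c_{f,\xi}=c_{f'\ox f,\;F\Psi(v\ox\xi)}
\qquad(f'\in V'^*,\ v\in V'^K).
\end{equation}
On the right $V'\ox V$ is a module through $\Delta_h$. With respect to
$\Delta_0$ the same element is $c_{(f'\ox f)F,\;\Psi(v\ox\xi)}$, which shows
that it lies in $\cE_W$.

By means of $F$ and $\Psi$ the $K$-modules form a module $C^*$-category over
the representations of $G_q$. Tannaka--Krein duality (cf.~\cite{DY,Ne})
attaches to each object $M$ a comodule $*$-algebra
$\bigoplus_\la V_\la^*\ox\Hom_K(M,\,M\ox V_\la)$, with a positive invariant
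functional given by the trace of the component $\la=0$. For
$M=\dC\oplus W^*$ the spaces $\cE_\dC$ and $\cE_W$ are corners of this
algebra, \eqref{action} is its multiplication, and the functional induces
our scalar products. Thus $\cE_\dC$ is a comodule $*$-algebra, and
\eqref{action} is a covariant $*$-representation which makes $\cE_W$ a
finitely generated projective module. At $h=0$ we have $F=\Psi=1$, and
\eqref{action} is the multiplication of sections by functions.

\begin{lemma}
\label{ident}
There are analytic functions $\gamma_\la$ with $|\gamma_\la|=1$ and
$\gamma_\la(0)=1$ such that $c_{f,e_\la}\mapsto\gamma_\la\,c_{f,v_\la}$ is
an isomorphism $\cE_\dC\to\cX_h$ of comodule $*$-algebras for every
$h\in\dR$.
\end{lemma}

\begin{proof}
Let $j^0:V^K\to V^\cB$ be the natural map with $j^0e_\la=v_\la$. Denote by
$m_{\la\mu}^\nu$ and $n_{\la\mu}^\nu$ the $V_\nu$-isotypic components of
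$v_\la\ox v_\mu$ and of $F\,j^0\,\Psi(e_\la\ox e_\mu)$. They are analytic by
Lemmas \ref{conv} and \ref{param}. Every comodule isomorphism
$\cE_\dC\to\cX_h$ is given by nonzero numbers $\gamma_\la$ as in the
statement, and it is multiplicative exactly if
\begin{equation}
\label{struct}
\gamma_\la\,\gamma_\mu\,m_{\la\mu}^\nu=\gamma_\nu\,n_{\la\mu}^\nu
\qquad(\la,\,\mu,\,\nu\in\Lambda).
\end{equation}
By \eqref{mult} this system has a solution in $1+h\,\dC[[h]]$. In particular
$m_{\la\mu}^\nu$ vanishes identically exactly if $n_{\la\mu}^\nu$ does. Let
$\Gamma$ be the subgroup of the free abelian group $\dZ^{(\Lambda)}$
generated by the elements $[\la]+[\mu]-[\nu]$ for the remaining triples. The
formal solution is a homomorphism on $\dZ^{(\Lambda)}$. By \eqref{struct}
its restriction $r$ to $\Gamma$ takes values in the meromorphic functions.

For generic $h$ we extend $r(h):\Gamma\to\dC^\times$ to $\dZ^{(\Lambda)}$
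and obtain an isomorphism $\iota$ of comodule algebras. Then
$\iota^\sharp(a)=\iota(a^*)^*$ is another one. Since $\iota$ preserves the
invariant functionals,
$\langle\iota^\sharp a,\,\iota b\rangle=\langle a,\,b\rangle$. So if $\iota$
corresponds to $(\gamma_\la)$, then $\iota^\sharp$ corresponds to
$(1/\bar\gamma_\la)$. Both solve \eqref{struct}, whence $|r(h)|=1$.

It follows that $r$ takes values in the group of analytic functions of
modulus one which equal $1$ at $h=0$. This group is divisible, so $r$
extends to $\dZ^{(\Lambda)}$ with values in it. The extension solves
\eqref{struct} for every $h$. The resulting algebra isomorphism is unitary,
so it preserves the adjoints of left multiplications, i.~e. the involution.
\end{proof}

Let $\pi$ denote the representation of $\cX$ on $\cE_W$ given by Lemma
\ref{ident} and \eqref{action}.

An invariant differential operator $P$ between homogeneous bundles on $G/K$
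is a linear map $\cE_W\to\cE_{W'}$ of the form
$c_{f,\xi}\mapsto c_{f,P_V\xi}$, with $P_V$ natural in $V$. We use this same
map for every $h$; it is a map of $\cH$-comodules. If $P$ is of first order,
then
\begin{displaymath}
P_V=\sum\nolimits_l p_l\ox\beta_l+1\ox\beta,
\end{displaymath}
where $\sum_l p_l\ox\beta_l\in\fm\ox\Hom(W,W')$ and $\beta\in\Hom(W,W')$ are
$K$-invariant. The point of the next lemma is that its constant does not
depend on $V$.

\begin{lemma}
\label{estim}
Let $P$ be of first order and $V'$ a $G$-module. There is a constant $C$,
depending on $P$, on $V'$ and continuously on $h$, such that
\begin{displaymath}
\|P_{V'\ox V}\,\Psi(v\ox\xi)-\Psi(v\ox P_V\xi)\|\le C\,\|v\|\,\|\xi\|
\end{displaymath}
for every $G$-module $V$ and all $v\in V'^K$, $\xi\in(V\ox W)^K$.
\end{lemma}

\begin{proof}
Passing to $W\oplus W'$ we may assume $W'=W$. We work on the space
$(V'\ox V\ox W)^K$, with legs numbered $1,\,2,\,3$. It is preserved by
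$A(w)$ and by
\begin{displaymath}
Q=\sum\nolimits_l p_l\ox1\ox\beta_l,\qquad P(w)=1\ox P_V+w\,Q .
\end{displaymath}
At each of the poles $k=-1,\,0,\,1$ the operator $P(k)$ commutes with the
residue $A_k$. For $k=0$ they act on different legs. For $k=1$ we have
$P(1)=P_{V'\ox V}$, and $t$ commutes with $p\ox1+1\ox p$. For $k=-1$ we note
that $t^\fk-t^\fm=(\sigma\ox\id)(t)$ commutes with
$\sigma(p)\ox1+1\ox p$, and that $\sigma(p)=-p$ for $p\in\fm$. Consequently
\begin{displaymath}
[P(w),\,A(w)]=\sum_k\frac{[P(w)-P(k),\,A_k]}{w-k}
=[Q,\;A_{-1}+A_0+A_1].
\end{displaymath}
The sum of the residues is $\hbar\,(2\,t^\fk_{12}+C^\fk_1)+s\,Z_1$. On
$K$-invariant vectors $C^\fk_1+t^\fk_{12}+t^\fk_{13}=0$, so there this sum
equals
\begin{displaymath}
A'=-\hbar\,(2\,t^\fk_{13}+C^\fk_1)+s\,Z_1 .
\end{displaymath}
Both $Q$ and $A'$ act on $V'\ox W$ only. Hence
$C=\|Q\|\,(1+2\,\|A'\|)$, with the norms taken on $V'\ox W$, is independent
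of $V$. For the unitary solution $Y_\delta$ in \eqref{psi} we obtain
\begin{displaymath}
\frac{\de}{\de w}\bigl(Y_\delta^{-1}P(w)\,Y_\delta\bigr)
=Y_\delta^{-1}\bigl(Q+[Q,A']\bigr)\,Y_\delta ,
\end{displaymath}
which has norm at most $C$. Integration from $\delta$ to $1-\delta$ gives
\begin{displaymath}
\|P(1)\,Y_\delta(1-\delta)-Y_\delta(1-\delta)\,P(0)\|
\le C+2\,\delta\,\|Q\| .
\end{displaymath}
We multiply from the left by the unitary $\delta^{-A_1}$, which commutes
with $P(1)$, and from the right by the unitary $\delta^{A_0}$, which
commutes with $P(0)$. In the limit $\|P(1)\,\Psi-\Psi\,P(0)\|\le C$.
\end{proof}

We say that a linear map $\cE_W\to\cE_{W'}$ has \emph{order} at most $m$ if
it sends the summand $\la$ into the sum of the summands $\la+\nu$, with
$\nu$ in a fixed finite set, and has norm $O((1+|\la|)^m)$ there. Orders add
under composition, and maps of order at most $0$ are bounded. An invariant
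differential operator of order $m$ has order at most $m$ in this sense.

Let $W$ carry a $K$-equivariant Clifford multiplication $\beta$ by $\fm$,
graded if $\dim G/K$ is even. Its \emph{Dirac operator} $D$ is given by
$D_V=\sum_l p_l\ox\beta(p_l)$, where $(p_l)$ is an orthonormal basis of the
real tangent space. Let $S$ be a spinor module of $\fm$. If $G/K$ is spin,
we may take $W=S$. We may always take $W=S\ox S$, with Clifford
multiplication and grading on the first factor; this gives the signature
operator.

\begin{theorem}
\label{constr}
Let $q>0$, let $\cX$ be the function algebra of any quantum symmetric space
of $G_q$, and let $W$, $W'$ be nonzero $K$-modules.
\begin{enumerate}
\item The covariant $*$-representation $\pi$ extends to a faithful
representation of $\overline\cX$ on the Hilbert space completion
$\overline\cE_W$.
\item If $P:\cE_W\to\cE_{W'}$ is an invariant differential operator of order
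$m$ and $a\in\cX$, then $P\,\pi(a)-\pi(a)\,P$ has order at most $m-1$. In
particular it is bounded if $m=1$.
\item For every Dirac operator $D$ as above,
$(\cX,\,\overline\cE_W,\,D)$ is a $G_q$-equivariant regular spectral
triple. The eigenvalues of $D$ and their multiplicities are those on $G/K$,
so its spectral dimension is $\dim G/K$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{norm} the operators $\pi(a)$ are bounded. Conjugation by the
unitary corepresentation on $\overline\cE_W$ defines an injective coaction
on the norm closure of $\pi(\cX)$. Averaging it with the faithful Haar state
of $C(G_q)$ gives a faithful state, whose composite with $\pi$ is $\varphi$.
This closure is therefore isomorphic to $\overline\cX$, which proves the
first assertion.

Let $P$ be of first order. Fix $\mu\in\Lambda$ and a basis $(f^k)$ of
$V_\mu^*$ dual to an orthonormal one, and let $a_k\in\cX$ correspond to
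$c_{f^k,e_\mu}$. Such elements span $\cX$. By \eqref{action} the commutators
$T_k=P\,\pi(a_k)-\pi(a_k)\,P$ are given by
\begin{displaymath}
T_k\,c_{f,\xi}=c_{f^k\ox f,\;F\eta},\qquad
\eta=P_{V_\mu\ox V}\,\Psi(e_\mu\ox\xi)-\Psi(e_\mu\ox P_V\xi).
\end{displaymath}
We have $\Delta(a_k)=\sum_lu_{kl}\ox a_l$ with a unitary matrix $(u_{kl})$.
Hence $\sum_k\pi(a_k^*)\,T\,\pi(a_k)$ is a comodule map whenever $T$ is one.
Expanding the commutators, we see that $\sum_kT_k^*T_k$ is a comodule map,
where adjoints are taken on the algebraic direct sums. It thus has the form
$\bigoplus_\la1\ox N_\la$ with $N_\la\ge0$. Let $\xi\in(V_\la\ox W)^K$ and
let $(g^i)$ be dual to an orthonormal basis of $V_\la$. Using \eqref{norm}
twice, and then Lemma \ref{estim}, we find
\begin{displaymath}
\langle\xi,\,N_\la\xi\rangle=\sum_{k,i}\|T_k\,c_{g^i,\xi}\|^2
=\sum_{k,i}\|c_{f^k\ox g^i,\;F\eta}\|^2=\|\eta\|^2\le C^2\,\|\xi\|^2 .
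\end{displaymath}
So $\|T_k\|\le C$. Since $T_k$ shifts $\la$ only by weights of $V_\mu$, it
has order at most $0$.

An invariant operator of order $m$ is a sum of operators
$\beta\circ\nabla^k$, $k\le m$, where $\nabla$ is the canonical connection
and $\beta$ is a map of $K$-modules. The maps $\beta$ commute with $\pi(a)$,
and $\nabla$ is invariant of first order. The second assertion follows by
the Leibniz rule for commutators.

The operator $D=\bigoplus_\la1\ox D_{V_\la}$ is a direct sum of self-adjoint
matrices which do not depend on $h$. It is therefore essentially
self-adjoint, equivariant and isospectral to the classical operator. In
particular its resolvent is compact. Parthasarathy's formula
(cf.~\cite{Pa}) gives $D_{V_\la}^2=|\la+\rho|^2+O(1)$, where $\rho$ is half
the sum of the positive roots. Hence $|D_{V_\la}|=|\la+\rho|+O(1)$, and the
derivation $[\,|D|,\,\cdot\,]$ preserves the maps of order at most $0$.
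These include $\pi(a)$ and $[D,\pi(a)]$, which proves regularity.
\end{proof}

\begin{proof}[Remark]
For $W=\bigwedge^k\fm^*$ we obtain finitely generated projective covariant
$\cX$-modules $\Omega^k$, which vanish for $k>\dim G/K$ and have the
classical decomposition into irreducible comodules. The exterior derivative
makes them a complex of comodules with a Hodge decomposition and cohomology
$H^*(G/K,\,\dC)$. The Leibniz rule takes the form that
$\omega\mapsto\de(a\,\omega)-a\,\de\omega$ is bounded for each $a\in\cX$.
Moreover, for every Dirac operator,
$\Lin\{\pi(a)\,[D,\pi(b)]\;|\;a,\,b\in\cX\}$ is a covariant first order
differential calculus in the sense of \cite{He} which consists of bounded
operators. Its coaction is conjugation by the corepresentation. We do not
claim that this calculus is finitely generated, and we leave open the
existence of a real structure and the determination of the dimension
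spectrum.
\end{proof}

\section{The index}
\label{index}

If $K$ has smaller rank than $G$, Dirac operators twisted by homogeneous
bundles have index zero (cf.~\cite{Bo}). To show that our spectral triples
are nontrivial we therefore have to deform arbitrary $\rK$-theory classes.

Let $I$ be a compact interval containing $0$. Let $\dA$ be the closure in
$\prod_{h\in I}\overline\cX_h$ of the span of the sections
$h\mapsto g(h)\,c_{f,v_\la}$ with $g\in C(I)$. The structure constants are
continuous, so $\dA$ is a $C^*$-algebra. It has evaluation homomorphisms
$\ev_h:\dA\to\overline\cX_h$.

We use the following classical theorem, which goes back to Hodgkin: since
$G$ is simply connected, a separable $G$-$C^*$-algebra $N$ with
$\rK_*^G(N)=0$ has $\rK_*(N)=0$ (cf.~\cite{MN,RS}). The next proof carries
the geometric resolutions of \cite{RS} along the parameter $h$.

\begin{lemma}
\label{lift}
The map $\ev_0:\rK_*(\dA)\to\rK^*(G/K)$ is surjective.
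\end{lemma}

\begin{proof}
By a \emph{family} we mean separable $G_{e^h}$-$C^*$-algebras $N_h$,
$h\in I$, together with a $C^*$-subalgebra $N\subset\prod_hN_h$ which is
stable under multiplication by $C(I)$. A morphism is a collection of
equivariant homomorphisms which maps $N$ into $N'$. Suspensions and mapping
cones are formed fibrewise. Let $\cK$ be the compact operators on the
Hilbert sum $H$ of countably many copies of each $V_\la$. Then $\cK\ox N$ is
a family, the coactions being twisted by the corepresentations on $H$. Let
$N^\natural$ consist of those elements of $\cK\ox N$ all of whose values are
invariant. We call $N$ \emph{tame} if
\begin{displaymath}
\ev_0:\rK_*(N^\natural)\to\rK_*\bigl((\cK\ox N_0)^G\bigr)=\rK_*^G(N_0)
\end{displaymath}
is bijective.

The passage to $N^\natural$ commutes with suspensions and mapping cones. By
the five lemma both operations preserve tameness. If $N$ is tame, so is
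$\cK\ox N$, because there is a strongly continuous family of unitary
intertwiners $H\ox H\to H$.

The family $\dA$ is tame. Indeed, let $V\subset H$ be a finite-dimensional
submodule. The invariant elements of $\End(V)\ox\overline\cX_h$ correspond
to the comodule maps from the dual of $\End(V)$ to
$\cX_h\cong\bigoplus_{\la\in\Lambda}V_\la^*$. They form a vector bundle over
$I$, whose continuous sections make up $\dA^\natural\cap(\End(V)\ox\dA)$. A
bundle of finite-dimensional $C^*$-algebras of constant dimension over an
interval is trivial. So $\ev_0$ is bijective on the $\rK$-theory of these
subalgebras, and their union is dense in $\dA^\natural$. For the same reason
the family $C(I)$ with trivial coactions is tame.

We now prove: if $N$ is tame, $\rK_0^G(N_0)=0$, and $\rK_1^G(N_0)$ has a
finite resolution by finitely generated free modules over the representation
ring $R(G)$, then $\rK_*(N)\to\rK_*(N_0)$ is surjective. We use induction on
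the number of terms of the resolution. If there are none, then
$\rK_*(N_0)=0$ by the theorem quoted above. Otherwise let
$R(G)^k\to\rK_1^G(N_0)$ be the first step. By tameness the images of the $k$
generators lift to $\rK_1(N^\natural)$. As $N^\natural$ is stable, we can
represent the lifts by homomorphisms $C_0(\dR)\to N^\natural$ with mutually
orthogonal ranges. They define a morphism of tame families
\begin{displaymath}
M=C(I)\ox C_0(\dR)^k\longrightarrow\cK\ox N ,
\end{displaymath}
which induces the given surjection at $h=0$. Its cone $N'$ is tame,
$\rK_0^G(N'_0)=0$, and $\rK_1^G(N'_0)$ is the kernel of that surjection. So
the induction hypothesis applies to $N'$. Compare the exact sequence
\begin{displaymath}
\rK_*(M)\to\rK_*(N)\to\rK_{*-1}(N')\to\rK_{*-1}(M)
\end{displaymath}
with its counterpart at $h=0$. Evaluation is bijective on the two outer
terms and surjective on the third. Hence it is surjective on the second.

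Finally, $\rK_*^G(C(G/K))$ is $R(K)$, in degree $0$. This is a finitely
generated module over $R(G)$, a polynomial ring over $\dZ$, so it has a
finite free resolution. We apply the above to the suspension of $\dA$.
\end{proof}

Let $[D_h]$ be the class in the $\rK$-homology of $\overline\cX_h$ of the
spectral triple of Theorem \ref{constr}. Its parity is that of
$n=\dim G/K$.

\begin{theorem}
\label{thindex}
Every $x\in\rK^n(G/K)$ has a lift $\tilde x\in\rK_n(\dA)$. For every such
lift and every $h\in I$,
\begin{displaymath}
\langle[D_h],\,\ev_h\tilde x\rangle=\langle[D_0],\,x\rangle ,
\end{displaymath}
the index given by the Atiyah--Singer formula on $G/K$. In particular the
class of the signature operator has infinite order for every quantum
symmetric space and every $q>0$. If $G/K$ is spin, the index map
$\rK_n(\overline\cX_h)\to\dZ$ of the spin Dirac operator is surjective.
\end{theorem}

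\begin{proof}
Lifts exist by Lemma \ref{lift}. We now argue as is done for quantum groups
in \cite{NT3}. The scalar products on $\cE_W$ depend continuously on $h$, so
the completion of $C(I)\ox\cE_W$ is a Hilbert $C(I)$-module. By Lemma
\ref{ident} and the first part of Theorem \ref{constr}, $\dA$ acts on it.
The operator $D$ is a direct sum of constant finite matrices whose
eigenvalues tend to infinity in modulus. It is thus self-adjoint and regular
on this module, with compact resolvent. The bound $\|T_k\|\le C$ in the
proof of Theorem \ref{constr} is uniform on $I$. Hence $D$ defines a class
in ${\rm KK}_n(\dA,\,C(I))$ whose fibre at $h$ is $\ev_h^*[D_h]$. By
homotopy invariance the latter is independent of $h$, which proves the
formula. For the Bott class $x$ of a coordinate ball the right-hand side is
$\pm\dim S$ if $W=S\ox S$, and $\pm1$ if $W=S$.
\end{proof}

\subsubsection*{Example 1: Quantum 2-sphere}

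For $G=\SU(2)$ the group $K$ is a circle, and $\cX$ runs through the
Podle\'s spheres with $0<c\le\infty$. For $W=S$ and the round metric of
radius one, $D$ has the eigenvalues $\pm k$, $k=1,\,2,\,\dots$, each with
multiplicity $2k$. Theorem \ref{constr} recovers the existence of
isospectral triples on these spheres (cf.~\cite{DLPS,DDLW}) without any
calculation of matrix elements.

\subsubsection*{Example 2: Quantum symmetric spaces of higher rank}

The spaces $\SU(N)/\SO(N)$ and, for even $N$, $\SU(N)/\SP(N)$ have the
dimensions $N(N+1)/2-1$ and $N(N-1)/2-1$. The calculi of \cite{He} on their
quantizations are free modules of rank $N(N+1)/2$ and $N(N-1)/2$. The
complex $\Omega^\bullet$ and the spectral triples of Theorem \ref{constr}
have the classical dimension. Except for the 2-sphere, $K$ has smaller rank
than $G$ here, and it is Theorem \ref{thindex} which shows the triples to be
nontrivial. Since $\SP(N)$ is simply connected, $\SU(N)/\SP(N)$ is spin, and
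its quantization has a $\rK$-theory class of index one for every $q>0$.

\end{document}
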